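\documentclass[aps,prb,onecolumn,notitlepage]{revtex4-1}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}

\begin{document}

\title{Universal magnetization jump in the $1/r^2$ quantum Ising chain:\\
a proof down to the quantum critical point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For the inverse square ferromagnetic Ising chain in a transverse field, the
thermal phase boundary is proved to be a continuous curve from the classical
transition to the quantum critical point, with a magnetization jump of exactly
$m^2=T/2J$ at every point. The critical temperature is bounded above and below
by powers of the ground-state magnetization, and by powers of the distance to
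the quantum critical point. A floating phase with infinite susceptibility
accompanies the whole curve on its ordered side. On the paramagnetic side the
susceptibility is finite.
\end{abstract}
\maketitle

\section{Introduction}

The Ising ferromagnet with $1/r^2$ interactions marks the border between chains
that order at positive temperature and chains that do not. Thouless argued that
its magnetization is discontinuous \cite{Thouless}, and the renormalization
group (RG) predicts a Kosterlitz-Thouless (KT) transition with the universal
jump $m^2=T/2J$ \cite{AYH,Kosterlitz}. For the classical chain much of this is
proved: the existence of order \cite{FS}, the inequality $m^2\ge T/2J$ in the
ordered phase \cite{ACCN,DGT,Wang}, and an intermediate phase with slowly
decaying correlations \cite{IN}. Recently Bhattacharya proved that the
inequality is saturated at the transition, for classical chains and for the
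spin-boson model \cite{Bhattacharya}.

Here I ask what remains of this picture under quantum fluctuations of arbitrary
strength. The Hamiltonian is
\begin{equation}
 \mathcal H=-\sum_{i<j}\frac{J}{|i-j|^2}\,\sigma^z_i\sigma^z_j
 -\Gamma\sum_i\sigma^x_i ,
 \label{eq:H}
\end{equation}
with Pauli matrices $\sigma^{x,z}_i$ and $\Gamma\ge0$. RG arguments \cite{Dutta}
and quantum Monte Carlo simulations \cite{Sandvik,Fukui} indicate that the
transition keeps its character. Humeniuk \cite{Humeniuk} traced the phase
boundary numerically towards the quantum critical point at
$\Gamma_c\approx2.524J$. He could identify KT scaling up to $\Gamma\approx2J$.
For $\Gamma\ge2.2J$ his transition temperatures are extrapolations that assume
the universal jump. Sharpness of the transition and continuity at the quantum
critical point have been proved for nearest-neighbour quantum Ising models
\cite{BG,Bjornberg}. I know of no proof of the jump for Eq.~\eqref{eq:H} at any
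$\Gamma>0$, nor of a proof that the thermal boundary reaches $\Gamma_c$.

The present work proves both statements and bounds the rate at which the
boundary approaches $\Gamma_c$. Two features have no classical counterpart.
Each spin becomes a fluctuating path in imaginary time, so the magnetization of
a block need not keep its sign in time. Moreover, the jump tends to zero at
$\Gamma_c$, so that estimates at fixed temperature do not suffice.

Sect.~\ref{sec:method} collects the tools. Sect.~\ref{sec:line} states and
proves the results, and Sect.~\ref{sec:summary} summarizes them. Four lemmas
are proved in the appendices.

\section{Method}
\label{sec:method}

\subsection{Path integral and correlation inequalities}

Energies are in units of $J$, and $\beta=1/T$. The chain is a ring whose length
$L$ is a power of two, and each coupling is summed over its periodic images. It
is convenient to allow any summable couplings $J_d=J_{-d}\ge0$ and to add a term
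$-h\sum_i\sigma_i^z$. Unless stated otherwise, $J_d=d^{-2}$ and $h=0$. For
couplings $w_d\ge0$ write $|w|=\sum_{d\neq0}w_d$.

Let $p=\lim_L (T/L)\ln\Tr e^{-\beta\mathcal H}$. At $T=0$, let $-p$ be the
ground-state energy per site. The pressure $p$ is convex in $(J,\Gamma,h)$, and
\begin{equation}
 |\Delta p|\le|\Delta T|\ln2+|\Delta\Gamma|+|\Delta h|
 +\tfrac12\sum_{d\ne0}|\Delta J_d| .
 \label{eq:lip}
\end{equation}
For $h>0$ let $m(h)=\partial_hp$, with finite-ring version $m_L(h)$. The
spontaneous magnetization and the susceptibility are
\begin{equation}
 m=m(T,\Gamma)=\lim_{h\downarrow0}m(h),\qquad
 \chi=\lim_{h\downarrow0}\partial_hm(h),
\end{equation}
and $m_0(\Gamma)=m(0,\Gamma)$. Since $m=\inf_{h>0}[p(h)-p(0)]/h$, it is upper
semicontinuous in $(T,\Gamma)$.

The Trotter formula with $N$ slices gives a classical ferromagnet on
$\mathbb Z_L\times\mathbb Z_N$. It has spatial couplings $\beta J_d/N$, field
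$\beta h/N$ and temporal coupling $\frac12\ln\coth(\beta\Gamma/N)$. As
$N\to\infty$ one obtains a probability measure $\Prob$ on $\beta$-periodic paths
$\sigma_i(\tau)=\pm1$, which inherits three classical facts.
\begin{itemize}
\item Griffiths' inequalities \cite{KS}: for $h\ge0$, correlations and truncated
pair correlations are nonnegative. Correlations increase with $J_d$ and $h$ and
decrease with $\Gamma$.
\item The GHS inequality \cite{GHS}: for $h\ge0$,
$\langle\sigma_x;\sigma_y\sigma_z\rangle\le
\langle\sigma_y\rangle\langle\sigma_x;\sigma_z\rangle+
\langle\sigma_z\rangle\langle\sigma_x;\sigma_y\rangle$.
In particular, $m_L(h)$ is concave for $h\ge0$.
\item The Lee-Yang theorem \cite{LY}: $m_L(h)$ is holomorphic with positive real
part for $\operatorname{Re}h>0$.
\end{itemize}
By Montel's theorem $m(h)$ is also holomorphic there, with
$\operatorname{Re}m(h)\ge0$, including at $T=0$. For fixed $h>0$ it is continuous
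in $(T,\Gamma)$, and $m_L(h)\to m(h)$ together with its derivatives.

Let $s_i=T\int_0^\beta\sigma_i(\tau)\,d\tau$. For an interval $I$, let
$u_I(\tau)$ and $s_I$ be the averages of $\sigma_i(\tau)$ and $s_i$ over $I$.
The triangular couplings $w^\ell_d=2(\ell-|d|)_+/\ell^3$ satisfy
\begin{equation}
 |w^\ell|=\frac{2(\ell-1)}{\ell^2},\qquad
 \frac12\sum_{i\ne j}w^\ell_{i-j}\sigma_i\sigma_j
 =\frac1\ell\sum_{|I|=\ell}u_I^2-\frac L{\ell^2}.
 \label{eq:triangle}
\end{equation}

\subsection{Reflection positivity}

Define $A$ by $\langle f,Af\rangle=\sum_{d\ge1}J_d\sum_i(f_{i+d}-f_i)^2$. Its
eigenvalues are $\hat A(k)=\pi|k|-k^2/2\ge\pi|k|/2$ for $|k|\le\pi$. For $g$
with zero sum put
$\|g\|_-^2=\langle g,A^{-1}g\rangle
=\sup_f\langle g,f\rangle^2/\langle f,Af\rangle$.

Up to single-site factors the weight of a path configuration is
$\exp(-\frac12\int\langle\sigma,A\sigma\rangle d\tau)$. Replacing $\sigma$ by
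$\sigma-Tf$ in this weight, with $f$ independent of $\tau$, multiplies it by
\[
 W_f=\exp\big(\langle Af,s\rangle-\tfrac T2\langle f,Af\rangle\big).
\]
Since $d^{-2}=\int_0^\infty te^{-t|d|}dt$ is a positive mixture of exponentials,
the interaction across a reflection between sites is a positive semidefinite
bilinear form. The chessboard estimate (Ref.~\cite{FILS}, Sec.~4) therefore
applies to the shifted paths. Tile the ring by an even number $n$ of equal
blocks $B$, and let $F_B\ge0$ depend on the paths in $B$. Then
\begin{equation}
 \E\Big[W_f\prod_BF_B\Big]\le
 \prod_B\E\big[W_{f^B}F_B^{\rm rep}\big]^{1/n}.
 \label{eq:chess}
\end{equation}
Here $f^B$ extends $f|_B$ to the ring by repeated reflection, and
$F_B^{\rm rep}$ is the product of the $n$ reflected copies of $F_B$.

Three standard consequences will be used. First, for an event $\mathcal E$ in
one block let $\|\mathcal E\|=\Prob(\mathcal E^{\rm rep})^{1/n}$. Expanding the
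product and using Eq.~\eqref{eq:chess} gives
$\|\bigcup_k\mathcal E_k\|\le\sum_k\|\mathcal E_k\|$. Second, single-site blocks
give Gaussian domination,
\begin{equation}
 \E W_f\le1,\qquad\text{that is,}\qquad
 \E e^{\langle g,s\rangle}\le e^{T\|g\|_-^2/2}.
 \label{eq:GD}
\end{equation}
Third, consider the equal-time structure factor
$S(k)=L^{-1}\E|\sum_je^{ikj}\sigma_j(0)|^2$. By Eq.~\eqref{eq:GD} the
corresponding Duhamel function is at most $b=T/\hat A(k)$, and $\beta$ times the
double commutator is at most $c=4\beta\Gamma$. The bound
$S\le b+\frac12\sqrt{bc}$ of Dyson, Lieb and Simon \cite{DLS} gives
\begin{equation}
 S(k)\le T/\hat A(k)+\sqrt{\Gamma/\hat A(k)}\qquad(k\ne0).
 \label{eq:IR}
\end{equation}
All of this holds for any couplings that are positive mixtures of exponentials.

\subsection{Four lemmas}

The first lemma bounds the cost of removing weak couplings. The idea of
compensating the removal by a field, and then lowering that field by Lee-Yang
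analyticity, is due to Bhattacharya \cite{Bhattacharya}. The version below is
uniform in $T\ge0$ and in the size of the magnetization.

\begin{lemma}\label{lem:LY}
Let $T\ge0$, $0\le w\le J$ and $|w|>0$.

(a) If $h>0$ and $0\le\mu\le m(h)$, then the chain with couplings $J-\lambda w$,
$0\le\lambda\le1$, has magnetization at least $\mu$ in the field $h+|w|\mu$.

(b) For each $\eta>0$ there is $\varepsilon>0$, depending only on $\eta$, with
the following property. If $\mu>0$, $h=|w|\mu$, $\mu\le m(h)$ and
$m(3h)\le(1+\varepsilon)\mu$, then at zero field
\[
 p(J)-p(J-w)\ge\tfrac12(1-\eta)|w|\mu^2 .
\]
\end{lemma}

For an event $\mathcal A$ with $\Prob(\mathcal A)=e^{-\lambda L}$, Jensen's
inequality gives
\begin{equation}
 \E[Y\mid\mathcal A]\le\lambda L+\ln\E e^Y .
 \label{eq:jensen}
\end{equation}
The second lemma uses this to control block spins after conditioning. An
overline denotes the expectation given $\mathcal A$, averaged over the intervals
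$I$ of a tiling by intervals of length $\ell$.

\begin{lemma}\label{lem:cond}
(a) If $\Prob$ is the zero-field measure, then for every $h>0$
\[
 \overline{(|s_I|-m_L(h))_+}\le\frac Th\Big(\lambda+\frac{\ln3}\ell\Big).
\]
(b) In any field, and for $0<b\le1$,
\[
 \overline{T\textstyle\int_0^\beta u_I^2\,d\tau-s_I^2}
 \le\frac{\lambda+1/\ell}b+3\beta\Gamma b .
\]
\end{lemma}

\begin{lemma}\label{lem:double}
$m(T,\Gamma)\le m(T/2,\Gamma)\le m_0(\Gamma)$.
\end{lemma}

The last lemma is the mean-field bound of Aizenman, Barsky and Fern\'andez
\cite{ABF}, proved for nearest-neighbour quantum models in Ref.~\cite{BG}.

\begin{lemma}\label{lem:ABF}
Let $T\ge0$. If $m(h)/h\to\infty$ as $h\downarrow0$ at $(T,\Gamma)$, then
$m(e^{-t}T,e^{-3t}\Gamma)^2\ge2t/(1+2t)$ for all $t>0$.
\end{lemma}

\section{Line of Kosterlitz-Thouless transitions}
\label{sec:line}

Let $\Omega$ be the set where $m>0$ in the quadrant $T>0$, $\Gamma\ge0$. Open
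and closed are meant relative to this quadrant. Put
$\Gamma_c=\sup\{\Gamma:m_0(\Gamma)>0\}$ and
$T_c(\Gamma)=\sup\{T:(T,\Gamma)\in\Omega\}$.

\begin{theorem}\label{thm:jump}
(a) Each ray $\Gamma=\gamma T$, $\gamma\ge0$, meets $\Omega$ in a segment
$0<T\le T_*(\gamma)$, and $T_*$ is positive and continuous. On the boundary
curve $T=T_*(\gamma)$,
\begin{equation}
 m^2=T/2 .
 \label{eq:jump}
\end{equation}
In the rest of $\Omega$ one has $m^2>T/2$, and $m$ is continuous on $\Omega$.

(b) Outside $\Omega$, $\chi<\infty$. In $\Omega$, $\chi=\infty$ wherever
$m^2<3T/4$. This region contains the intersection of $\Omega$ with a
neighbourhood of the whole curve.
\end{theorem}

\begin{theorem}\label{thm:end}
One has $0<\Gamma_c\le\pi^2/3$ and $m_0(\Gamma_c)=0$. No point with
$\Gamma\ge\Gamma_c$ belongs to $\Omega$, and the curve tends to
$(T,\Gamma)=(0,\Gamma_c)$ as $\gamma\to\infty$. There are constants $c,C,K>0$
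such that for all $0\le\Gamma<\Gamma_c$
\begin{gather}
 c\,m_0(\Gamma)^K\le T_c(\Gamma)\le2\,m_0(\Gamma)^2,\label{eq:Tc}\\
 \tfrac25\,(1-\Gamma/\Gamma_c)\le m_0(\Gamma)^2\le C(\Gamma_c-\Gamma)^{2/K}.
 \label{eq:m0}
\end{gather}
Every positive temperature below the lower bound in Eq.~\eqref{eq:Tc} is
ordered.
\end{theorem}

In particular, $T_c(\Gamma)$ lies between constant multiples of
$(\Gamma_c-\Gamma)^{K/2}$ and $(\Gamma_c-\Gamma)^{2/K}$. The proofs rest on four
propositions.

\subsection{Energy and entropy of domain walls}

The first proposition makes Thouless' argument rigorous. Simon and Sokal did so
for the classical chain under a clustering hypothesis \cite{SS}. That hypothesis
is avoided here by locating the domain walls one binary digit at a time.

\begin{proposition}\label{prop:thouless}
If $T>0$ and $m>0$, then $m^2\ge T/2$. If also $m^2<3T/4$, then $\chi=\infty$.
\end{proposition}

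\begin{proof}
Work in a field $h>0$. All estimates are taken with $L\to\infty$ and then
$h\downarrow0$ at fixed lengths $\ell$ and $r$, along subsequences on which the
correlations converge. Let $G(d)\ge m^2$ be the limit of
$\E\,\sigma_0(0)\sigma_d(0)$.

\emph{Clustering.} At a fixed field $h'>0$ and for $|I|=\ell$, the Griffiths and
GHS inequalities give $\Var s_I\le T\partial_hm_L(h')/\ell\le T/(h'\ell)$.
Lemma~\ref{lem:cond}(b) with $\lambda=0$ then shows $\E u_I^2\to m(h')^2$ as
$\ell\to\infty$. Since $\E u_I^2$ increases with the field and $h'$ is
arbitrary, in the limit $h\downarrow0$ one has $\E u_I^2\to m^2$. Hence
$\Var s_I\to0$, and $G(d)-m^2\to0$ in the Ces\`aro sense.

\emph{Energy.} Let $r$ be a power of two. Choose $x\in[-r,0)$ and $y\in[r,2r)$
uniformly and independently. Let $\Prob_{xy}$ be the image of $\Prob$ under
reversal of the paths in $[x,y)$. Its relative entropy with respect to $\Prob$
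is the mean increase of the action:
\[
 D(\Prob_{xy}\|\Prob)=4\beta\sum_{d\ge1}\frac{\min(d,y-x)}{d^2}\,G(d)
 \le(4\beta m^2+o(1))\ln r .
\]

\emph{Entropy.} Let $\tilde\Prob$ be the average of the $\Prob_{xy}$, and let
$\tilde\sigma$ be the reversed configuration. Then
\[
 D(\tilde\Prob\|\Prob)=\E_{x,y}D(\Prob_{xy}\|\Prob)-2\ln r+H(x,y\mid\tilde\sigma),
\]
where $H$ is the conditional Shannon entropy. Given its leading binary digits,
$x$ is uniform in a dyadic interval $I$ of length $\ell$ with midpoint $x_I$.
Given $x$, the sum $\sum_{i\in I}\tilde s_i$ has mean $2m(x-x_I)$. Its variance
is at most $\ell^2\Var s_I=o(\ell^2)$, because covariances are nonnegative. Its
sign therefore gives the next digit of $x$ with an error probability that
vanishes as $\ell\to\infty$. Fano's inequality and the chain rule give
$H(x\mid\tilde\sigma)=o(\ln r)$, and the same holds for $y$. Thus
\[
 D(\tilde\Prob\|\Prob)\le(4\beta m^2-2+o(1))\ln r .
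\]
The left side is nonnegative, so $2\beta m^2\ge1$.

Finally, let $\mathcal B=\{s_{[0,r)}<0\}$. Then $\tilde\Prob(\mathcal B)\to1$, and
$D(\tilde\Prob\|\Prob)\ge-\tilde\Prob(\mathcal B)\ln\Prob(\mathcal B)-\ln2$.
Consequently
\[
 \chi\ge\beta r\Var s_{[0,r)}\ge\beta rm^2\,\Prob(\mathcal B)
 \ge r^{3-4\beta m^2-o(1)} ,
\]
which diverges if $4\beta m^2<3$.
\end{proof}

\subsection{Renormalization group picture}

Let $r$ be a power of two. A \emph{cell} is an interval of $r$ sites, and a
\emph{block} consists of two adjacent cells. A block is \emph{$\rho$-good} if
both cells have $s_I\ge\rho$ or both have $s_I\le-\rho$. Otherwise it is
\emph{$\rho$-bad}. Define
\[
 z_L(r,\rho)=\|\text{the block is $\rho$-bad}\|,\qquad
 z(r,\rho)=\limsup_{L\to\infty}z_L(r,\rho).
\]
This quantity plays the role of the kink fugacity. If $S$ is a set of blocks of
one tiling and $f$ is constant on each of them, Eqs.~\eqref{eq:chess} and
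\eqref{eq:GD} give
\begin{equation}
 \E\big[1_{\{\text{all blocks of }S\text{ are bad}\}}\,e^{\langle Af,s\rangle}\big]
 \le z_L^{|S|}\,e^{T\langle f,Af\rangle/2}.
 \label{eq:mixed}
\end{equation}

The next proposition shows that a small fugacity flows to zero when
$2\rho^2>T$. The scheme of overlapping blocks follows Duminil-Copin, Garban and
Tassion \cite{DGT}, with Eq.~\eqref{eq:mixed} in place of their percolation
estimates. A different Gaussian bound on interfaces appears in
Ref.~\cite{Bhattacharya}.

\begin{proposition}\label{prop:RG}
For each $a>1$ there are $c_a,b_a>0$, independent of $T$ and $\Gamma$, with the
following property. Suppose that $0<\rho_\infty<\rho_0\le1$, that
$2\rho_\infty^2\ge aT>0$, and that $z(r,\rho_0)\le c_a(\rho_0-\rho_\infty)^{b_a}$
for some $r$. Then $m\ge\rho_\infty$.
\end{proposition}

\begin{proof}
Fix $\kappa\in(0,\frac14)$ with $a(1-4\kappa)\ge1+8\kappa$. Let
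$\rho\in[\rho_\infty,1]$ and $z_L=z_L(r,\rho)$. Let $Q$ be a large power of two,
and put $D=\lceil Q^{1-\kappa^2}\rceil$.

\emph{Bad large blocks.} Consider a large block made of $2Q$ cells
$c_1,\dots,c_{2Q}$, and the overlapping blocks $B_i=c_i\cup c_{i+1}$. Label each
cell $+$, $-$ or $0$ according as $s_I\ge\rho$, $s_I\le-\rho$ or neither. For
$D\le i\le2Q-D$, let $\mathcal E_i^\pm$ be the following event: $B_i$ is bad,
and for $3\le j\le D$ the $j$th cell to the left of its centre has label $\pm$
while the $j$th cell to the right has label $\mp$.

Suppose that no two $B_i$ with indices of equal parity are bad. Then at most two
$B_i$ are bad, so there are at most two zeros and at most three runs of equal
labels. A run of zeros that touches neither end has length one and accounts for
both bad blocks. Hence, if $+$ and $-$ each occur more than $2D$ times, there
are a $+$ run and a $-$ run, both longer than $D$, that are adjacent or
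separated by a single zero. In that case some $\mathcal E_i^\pm$ occurs.
Otherwise all but at most $3D$ cells have the same nonzero label, and the large
block is $(\rho-6D/Q)$-good.

Reflections of the large block preserve the parity of $i$. By
Eq.~\eqref{eq:chess}, each of the at most $Q^2$ pairs of equal parity therefore
contributes at most $z_L^2$, and
\begin{equation}
 z_L(Qr,\rho-6D/Q)\le Q^2z_L^2+4Q\max_{i,\pm}\|\mathcal E_i^\pm\| .
 \label{eq:split}
\end{equation}

\emph{Cost of a wall.} The event $(\mathcal E_i^\pm)^{\rm rep}$ has $n=L/(2Qr)$
walls of alternating orientation, at least $2D$ cells apart. They sit on a set
$S$ of $n$ bad blocks of one tiling. Put $\theta=a/\rho$, so that
$T\theta^2\le2a$, and let
\[
 \Lambda=\sum_{j,k=3}^D(j+k)^{-2}\ge\ln(D/12).
\]
For a function $\varphi$ on the ring, let $\varphi_j^\pm$ be its average over the
$j$th cell on the $\pm$ side of a wall. Define $g$ by
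\[
 \langle g,\varphi\rangle=\theta\sum_{\rm walls}\ \sum_{j,k=3}^D
 \frac{\varphi_j^+-\varphi_k^-}{(j+k)^2}.
\]
On the event, $\langle g,s\rangle\ge2na\Lambda$. Sites in the two cells of a
term are less than $(j+k)r$ apart, and no pair of sites occurs twice. The
Cauchy-Schwarz inequality thus gives
$\langle g,\varphi\rangle^2\le n\theta^2\Lambda\langle\varphi,A\varphi\rangle$,
that is, $\|g\|_-^2\le n\theta^2\Lambda$.

Let $f$ be $0$ on the blocks of $S$, linear on the cells with $j=2$, and
$\pm\theta/2$ on the rest of the $\pm$ regions. Then
$\langle g,f\rangle=n\theta^2\Lambda$. Furthermore,
$\sum_i|f_{i+d}-f_i|\le nd\theta$ and $|f_{i+d}-f_i|\le\theta\min(1,d/r)$.
Splitting the sum over $d$ at $r$ and $Qr$ gives
\[
 \langle f,Af\rangle\le n\theta^2\Big(\sum_{d\le r}\frac1r
 +\sum_{r<d\le Qr}\frac1d+\sum_{d>Qr}\frac{2Qr}{d^2}\Big)
 \le n\theta^2(\ln Q+3).
\]
Therefore
$\|g-Af\|_-^2=\|g\|_-^2-2\langle g,f\rangle+\langle f,Af\rangle
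\le n\theta^2(\ln Q+3-\Lambda)$.

Bound the indicator of the event by that of ``all blocks of $S$ are bad'' times
$e^{\langle g,s\rangle-2na\Lambda}$. Write $g=Af+(g-Af)$ and apply H\"older's
inequality with exponents $1/(1-\kappa)$ and $1/\kappa$. Using
Eq.~\eqref{eq:mixed} for the first factor and Eq.~\eqref{eq:GD} for the second,
\begin{align*}
 \|\mathcal E_i^\pm\|&\le z_L^{1-\kappa}\exp\Big[-2a\Lambda
 +\frac{a(\ln Q+3)}{1-\kappa}+\frac{a(\ln Q+3-\Lambda)}\kappa\Big]\\
 &\le C_a\,z_L^{1-\kappa}\,Q^{-a(1-4\kappa)} .
\end{align*}
The last step uses $\Lambda\ge(1-\kappa^2)\ln Q-\ln12$.

\emph{Iteration.} Suppose $z(r,\rho)\le\zeta$, and choose
$Q\in[\zeta^{-1/4},2\zeta^{-1/4})$. If $\zeta$ is small in terms of $a$,
Eq.~\eqref{eq:split} gives
\[
 z\big(Qr,\rho-12\zeta^{\kappa^2/4}\big)
 \le4\zeta^{3/2}+4C_a\zeta^{1+\kappa}\le\zeta^{1+\kappa/2}.
\]
Iterate this, starting from $\zeta_0=c_a(\rho_0-\rho_\infty)^{b_a}$. The total
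decrease of $\rho$ is at most $C_a'\zeta_0^{\kappa^2/4}$. With $b_a=4/\kappa^2$
and $c_a$ small, this is less than $\rho_0-\rho_\infty$. Hence
$z(r_j,\rho_\infty)\to0$ along a sequence $r_j\to\infty$.

A given block is bad with probability at most $z_L$. For a cell $I$ of length
$r_j$, Lemma~\ref{lem:cond}(a) with $\lambda=0$ now gives
\[
 \rho_\infty\big(1-z_L(r_j,\rho_\infty)\big)\le\E|s_I|
 \le m_L(h)+\frac{T\ln3}{hr_j}.
\]
Let $L\to\infty$, then $j\to\infty$, then $h\downarrow0$.
\end{proof}

\subsection{Phase boundary in the $T$-$\Gamma$ plane}

The flow can be started near every ordered point.

\begin{proposition}\label{prop:start}
Let $T>0$ and $0<\rho<m(T,\Gamma)$. Then $z(r,\rho)\to0$ as $r\to\infty$,
uniformly over parameters within distance $r^{-2}$ of $(T,\Gamma)$.
\end{proposition}

\begin{proof}
Write $m=m(T,\Gamma)$. Suppose the claim fails. Then there are $\lambda_0$ and a
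sequence of $r$, with such parameters, for which the event $\mathcal A$ that all
blocks of a tiling are bad has $\Prob(\mathcal A)\ge e^{-\lambda_0L/r}$ for
infinitely many $L$. Fix an integer $n$, and let $\ell$ run over
$r/2,r/4,\dots,r/2^n$. Error terms refer to $L\to\infty$ followed by
$r\to\infty$, at fixed $n$.

Put $w=\frac14\sum_\ell w^\ell$. Then
$w_d\le\frac12\sum_{\ell>|d|}\ell^{-2}\le d^{-2}$ and $|w|=O(1/r)$. Since
$m(h)\downarrow m$, Lemma~\ref{lem:LY}(b) with $\mu=m$ gives
\[
 p(J)-p(J-w)\ge\tfrac12|w|m^2-o(1/r).
\]
By Eq.~\eqref{eq:lip} this also holds at the perturbed parameters. Apply
Eq.~\eqref{eq:jensen} to
$Y=-\frac12\int\sum_{i\ne j}w_{i-j}\sigma_i\sigma_j\,d\tau$, for which
$\ln\E e^Y$ is $-\beta L$ times the finite-ring pressure difference. Let
$q_\ell$ be the expectation of $T\int u_I^2d\tau$ given $\mathcal A$, averaged
over all intervals of length $\ell$. Eq.~\eqref{eq:triangle} yields
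\begin{equation}
 \frac\beta4\sum_\ell\frac{m^2-q_\ell}\ell\le\frac{\lambda_0+o(1)}r .
 \label{eq:budget}
\end{equation}

Now average Lemma~\ref{lem:cond} over all tilings. Use part (b) with
$b=r^{-1/2}$, and part (a) with a fixed $h$ that is sent to zero afterwards.
Since $s_I^2\le m^2-(m^2-s_I^2)_++2(|s_I|-m)_+$, one obtains
\[
 m^2-q_\ell\ge\overline{(m^2-s_I^2)_+}-o(1).
\]

Every bad block contains an interval of length $\ell$ with $|s_I|\le\rho$.
Indeed, moving an interval by one site changes $s_I$ by at most $2/\ell$. If all
intervals in the block had $|s_I|>\rho\ge1/\ell$, they would have a common sign
and the block would be good. The translates of this interval by
$0,1,\dots,\lfloor(m-\rho)\ell/4\rfloor$ sites have $|s_I|\le(m+\rho)/2$, and so
$m^2-s_I^2\ge m(m-\rho)/2$. Their left ends lie in the same block. Therefore
\[
 m^2-q_\ell\ge\frac{m(m-\rho)^2}{16}\,\frac\ell r-o(1).
\]
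Eq.~\eqref{eq:budget} now gives $n\beta m(m-\rho)^2\le64\lambda_0$, which is
false for large $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:jump}(a)]
By Proposition~\ref{prop:thouless}, $\Omega=\{m^2\ge T/2\}$. This set is closed
by upper semicontinuity, and it lies in $T\le2$.

Suppose $m^2>T/2$, and choose $\sqrt{T/2}<\rho_\infty<\rho_0<m$. By
Proposition~\ref{prop:start}, the hypotheses of Proposition~\ref{prop:RG} hold
in a neighbourhood of $(T,\Gamma)$, for some $a>1$ and some $r$. Hence
$m\ge\rho_\infty$ in that neighbourhood. The point is thus interior to $\Omega$,
and $m$ is lower semicontinuous there. At points with $m^2=T/2$, lower
semicontinuity on $\Omega$ follows from Proposition~\ref{prop:thouless}. So $m$
is continuous on $\Omega$.

Moving towards the origin along a ray is equivalent to increasing $J$, so it
does not decrease $m$. Every ray meets $\Omega$ by
Proposition~\ref{prop:lowT} below, applied to $m_0(0)=1$. The intersection is
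therefore a segment $0<T\le T_*(\gamma)$, with $m^2>T/2$ for $T<T_*$. Its
endpoint is not interior to $\Omega$, so Eq.~\eqref{eq:jump} holds there.
Finally, $T_*$ is upper semicontinuous because $\Omega$ is closed, and lower
semicontinuous because the points with $T<T_*$ are interior.
\end{proof}

\subsection{Position of the floating phase}

\begin{proof}[Proof of Theorem~\ref{thm:jump}(b)]
If $m=0$ and $\chi=\infty$, then $m(h)/h\to\infty$. By Lemma~\ref{lem:ABF},
$(T,\Gamma)$ is then a limit of points of the closed set $\Omega$, which
contradicts $m=0$. The divergence for $m^2<3T/4$ is
Proposition~\ref{prop:thouless}. The set $\{m^2<3T/4\}$ is open by upper
semicontinuity, and it contains the curve by Eq.~\eqref{eq:jump}.
\end{proof}

Fig.~1 of Ref.~\cite{Humeniuk} shows a floating phase with infinite
susceptibility at temperatures above the magnetization jump.
Theorem~\ref{thm:jump}(b) excludes this for every $\Gamma$. The floating phase
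lies below the jump and is magnetized, as is known for $\Gamma=0$
\cite{ABF,IN,Bhattacharya}.

\subsection{Approach to the quantum critical point}

Near $\Gamma_c$ the flow has to be started from information about the ground
state. Comparing pressures at $T=0$ and $T>0$ only reaches lengths well below
$\beta$. Lemma~\ref{lem:cond}(b) only prevents block spins from fluctuating in
time at lengths well above $\beta$. The infrared bound connects the two ranges.

\begin{proposition}\label{prop:lowT}
There are $c,K>0$ with the following property. If $m_0=m_0(\Gamma)>0$, $T>0$,
$\Gamma'\ge0$ and $T+|\Gamma'-\Gamma|\le cm_0^K$, then $m(T,\Gamma')\ge m_0/80$.
\end{proposition}

\begin{proof}
Uncoupled spins have magnetization at most $h/\Gamma$. Lemma~\ref{lem:LY}(a)
with $w=J$ therefore gives $m_0\le|J|m_0/\Gamma$, so that
$\Gamma\le|J|=\pi^2/3$. Below, $C$ denotes absolute constants. Put
$\delta=cm_0^K$. Each smallness condition on $\delta$ will hold once $c$ is small
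and $K$ is large, independently of $\Gamma$.

Let $\rho=m_0/40$, let $r\in[\beta^3,2\beta^3)$ be a power of two, and let
$R=r/\rho\le\beta^4$. For $d\in\mathbb Z$ define
\[
 v_d=\frac12\int_0^{1/R}te^{-t|d|}\,dt,\qquad
 \hat v(k)=\frac12\int_0^{1/R}\frac{t\sinh t}{\cosh t-\cos k}\,dt .
\]
Elementary estimates of the second integral give
\begin{equation}
 0\le\hat v(k)\le\frac2R,\qquad
 |1-e^{ik}|^2\,\hat v(k)\le\frac1{R^3},\qquad
 \hat v(k)\ge\frac1{10R}\ \text{ for }|k|\le\frac1R .
 \label{eq:v}
\end{equation}
The couplings $J'=J-v$ are a positive mixture of exponentials, and $J'\ge J/2$.
Let $\Prob$ and $\Prob'$ be the path measures at $(T,\Gamma')$ with couplings $J$
and $J'$.

\emph{Step 1: order at an intermediate length.} In this paragraph $m(h)$ refers
to $(0,\Gamma)$. Take $\varepsilon$ from Lemma~\ref{lem:LY}(b) with
$\eta=\frac12$. Let $h_j=3^{-j}c_1m_0^5$, with a small absolute constant $c_1$
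fixed in Step 2. Since $m_0\le m(h_j)\le1$, some $j$ with
$1\le j\le1+\ln(1/m_0)/\ln(1+\varepsilon)$ satisfies
$m(3h_j)\le(1+\varepsilon)m(h_j)$. Put $h=h_j$, $\mu=m(h)$ and
$\ell=\lceil\mu/h\rceil$. Then
\[
 h\mu\ge\tfrac13c_1\,m_0^{\,6+\ln3/\ln(1+\varepsilon)},\qquad
 \ell\ge m_0^{-4}/c_1 .
\]
Let $w$ be the multiple of $w^\ell$ with $|w|=h/\mu$. For $\mu/h\ge5$ one has
$w\le w^\ell\le J/2$. By Lemma~\ref{lem:LY}(b), $p(J)-p(J-w)\ge h\mu/4$ at
$(0,\Gamma)$.

Now pass to $(T,\Gamma')$ and $J'$. By Eq.~\eqref{eq:lip} each of the two
pressures changes by at most $\delta+1/R\le2\delta$. If $\delta\le h\mu/80$, it
follows that $p(J')-p(J'-w)\ge|w|\mu^2/5$ at $(T,\Gamma')$. By convexity, the
$w$-weighted average of $\E'\sigma_0(0)\sigma_d(0)$ is at least $\mu^2/3$ for
large $L$. Eq.~\eqref{eq:triangle} then gives $\E'u_I^2\ge m_0^2/3$ for
$|I|=\ell$.

\emph{Step 2: order at length $R$.} One has
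$\E'u_I^2\le L^{-1}\sum_k\min(1,\pi^2/k^2\ell^2)\,S'(k)$. By Eq.~\eqref{eq:IR}
with $\hat A'\ge\hat A/2$, the modes with $|k|>1/R$ contribute at most
$C(T\ln R+\ell^{-1/2})$ for large $L$. This is at most $m_0^2/12$ when $c_1$ and
then $\delta$ are small. Hence $L^{-1}\sum_{|k|\le1/R}S'(k)\ge m_0^2/4$.

Let $V=\frac12\int_0^\beta\langle\sigma,v\sigma\rangle d\tau$, so that
$\Prob'=e^{-V}\Prob/\E e^{-V}$. Jensen's inequality and Eq.~\eqref{eq:v} give
\begin{equation}
 \ln\E e^{-V}\le-\E'V\le-\frac{\beta L}R\,\frac{m_0^2}{80}.
 \label{eq:V}
\end{equation}

\emph{Step 3: the fugacity is small.} Tile the ring by cells of length $r$. At
each time, write $\sigma$ as its cell average plus a remainder. The remainder is
the discrete gradient of a function bounded by $r$. By Eq.~\eqref{eq:v},
\[
 V\le\frac{\beta L}R\,(2q+\rho^2),
\]
where $q$ is the average of $u_I(\tau)^2$ over cells and times.

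Let $\mathcal A$ be the event that $|s_I|\le2\rho$ in every cell, and suppose
$\Prob(\mathcal A)\ge e^{-\sqrt\beta L/r}$. Lemma~\ref{lem:cond}(b) with
$b=\beta^{-2}$ gives $\E[q\mid\mathcal A]\le4\rho^2+C\beta^{-1/2}$. Combining
Eq.~\eqref{eq:jensen} for $Y=-V$ with Eq.~\eqref{eq:V},
\[
 m_0^2/80\le9\rho^2+C\beta^{-1/2}+\beta^{-1/2}/\rho .
\]
Since $9\rho^2=9m_0^2/1600$, this is false for small $\delta$. So the event that
both cells of a block have $|s_I|\le2\rho$ has norm at most $e^{-2\sqrt\beta}$.

In any other $\rho$-bad block, the two cell averages differ by at least $\rho$.
Fix the sign of the difference and repeat the event by reflection. Let
$g=\beta\rho/r$ on the cells with the larger average and $g=-\beta\rho/r$ on the
others. Then $\langle g,s\rangle\ge\beta\rho^2$ per block. The function $g$ has
zero sum and period $4r$, so only modes with $\hat A\ge\pi^2/(4r)$ occur in it.
Hence $\|g\|_-^2\le\beta^2\rho^2$ per block, and by Eq.~\eqref{eq:GD} the event
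has norm at most $e^{-\beta\rho^2/2}$. Altogether
\[
 z(r,\rho)\le e^{-2\sqrt\beta}+2e^{-\beta\rho^2/2}.
\]
For small $\delta$, Proposition~\ref{prop:RG} applies with $a=2$, $\rho_0=\rho$
and $\rho_\infty=\rho/2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:end}]
The bound $\Gamma_c\le\pi^2/3$ was shown at the start of the last proof. On
$\Omega$, Proposition~\ref{prop:thouless} and Lemma~\ref{lem:double} give
$T\le2m^2\le2m_0(\Gamma)^2$. Proposition~\ref{prop:lowT} with $\Gamma'=\Gamma$
gives the lower bound in Eq.~\eqref{eq:Tc} and the last assertion of the
theorem.

Whenever $m_0(\Gamma)>0$, apply Proposition~\ref{prop:lowT} with
$T=\Gamma'-\Gamma=\frac c2m_0(\Gamma)^K$. Lemma~\ref{lem:double} gives
$m_0(\Gamma')>0$, and so $\Gamma_c-\Gamma\ge\frac c2m_0(\Gamma)^K$. This proves
$\Gamma_c>0$, $m_0(\Gamma_c)=0$ and the upper bound in Eq.~\eqref{eq:m0}. It
follows that $\Omega\subset\{\Gamma<\Gamma_c\}$.

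For $\Gamma>0$, apply Lemma~\ref{lem:ABF} at $(0,\Gamma_1)$ with
$t=\frac13\ln(\Gamma_1/\Gamma)$, and let $\Gamma_1\uparrow\Gamma_c$. In the limit
$t\ge\frac13(1-\Gamma/\Gamma_c)$, which gives the lower bound in
Eq.~\eqref{eq:m0}.

Finally, $\gamma T_*(\gamma)<\Gamma_c$, so $T_*\to0$ as $\gamma\to\infty$. For
each $0<\Gamma_1<\Gamma_c$ the point $(\Gamma_1/\gamma,\Gamma_1)$ is ordered when
$\gamma$ is large. Hence $\gamma T_*(\gamma)\to\Gamma_c$.
\end{proof}

\section{Summary}
\label{sec:summary}

The magnetization of the $1/r^2$ quantum Ising chain jumps by exactly
$\sqrt{T/2J}$ along its entire thermal phase boundary. This includes the range
of transverse fields in which simulations could not resolve KT scaling. The
boundary ends at the quantum critical point, and its approach is bounded on both
sides by power laws. The floating phase exists for every $\Gamma<\Gamma_c$ and
lies on the ordered side.

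Some questions remain open. The exponent $K$ is not explicit. Scaling theory
suggests $T_c\propto m_0^2$, of which only the upper bound is proved here. I have
not derived the essential singularity of the correlation length, and I have not
shown that $\chi$ is finite for $m^2>3T/4J$. The theorems give no new numerical
values of $T_c(\Gamma)$.

\appendix

\section{Removal of weak couplings}

\begin{proof}[Proof of Lemma~\ref{lem:LY}]
(a) By continuity it suffices to treat finite $L$ and $T>0$, with
$\mu\le m_L(h)$. Let $\phi(\lambda)$ be the magnetization with couplings
$J-\lambda w$ in the field $h+\lambda|w|\mu$. The GHS inequality gives
$\phi'\ge|w|(\mu-\phi)\,\partial_hm_L$. Since $\phi(0)\ge\mu$, it follows that
$\phi\ge\mu$ on $[0,1]$. Raising the field to $h+|w|\mu$ preserves this bound.

(b) Assume $\eta<1$. Let $F(t)$ be $1/\mu$ times the magnetization with couplings
$J-w$ in the field $th$. By (a) and Griffiths' inequalities,
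$1\le F\le1+\varepsilon$ on $[2,3]$. The holomorphic functions on
$\operatorname{Re}t>0$ with nonnegative real part and $|F(2)|\le2$ form a normal
family. By Vitali's theorem, a sequence in this family that tends to $1$ on
$[2,3]$ does so locally uniformly. Hence there is $\varepsilon\le\eta/8$,
depending only on $\eta$, that forces $F\ge1-\eta/12$ on $[\eta/12,2]$. Then
$\int_0^2F\,dt\ge2-\eta/4$. Displaying the field as a second argument,
\begin{align*}
 p(J-w,2h)-p(J-w,0)&\ge(2-\eta/4)\,h\mu,\\
 p(J,2h)-p(J-w,2h)&\ge\tfrac12|w|\mu^2,\\
 p(J,0)-p(J,2h)&\ge-2(1+\varepsilon)\,h\mu .
\end{align*}
The second line follows by integrating over $\lambda$, since by (a) every pair
correlation is at least $\mu^2$. Add the three lines and use $h=|w|\mu$.
\end{proof}

\section{Block spins after conditioning}

\begin{proof}[Proof of Lemma~\ref{lem:cond}]
(a) Let $\epsilon_i\in\{0,\pm1\}$ have support $U$. Expanding the exponential and
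using Griffiths' inequalities,
\[
 \E e^{\beta h\sum_i\epsilon_is_i}\le\E e^{\beta h\sum_{i\in U}s_i}
 \le e^{\beta h|U|m_L(h)} .
\]
Summing over the patterns that are constant on each interval gives
$\E\exp[\beta h\ell\sum_I(|s_I|-m_L(h))_+]\le3^{L/\ell}$. Now apply
Eq.~\eqref{eq:jensen}.

(b) Let $b_i=\pm b$, $B=\sum_ib_i\sigma_i^z$ and
$\mathcal H_B=e^B\mathcal He^{-B}$. The Hermitian part of $\mathcal H_B$ is
$\mathcal H'=\mathcal H-\Gamma(\cosh2b-1)\sum_i\sigma^x_i$. For Schatten norms,
$\|e^{-\tau\mathcal H_B}\|_q\le\|e^{-\tau\mathcal H'}\|_q$
(Ref.~\cite{Bhatia}, Theorem~IX.3.1). H\"older's inequality for traces, with
$q=\beta/\tau$, therefore gives
\[
 \E e^{\sum_ib_i(\sigma_i(\tau)-\sigma_i(0))}
 =\frac{\Tr e^{-(\beta-\tau)\mathcal H}e^{-\tau\mathcal H_B}}
       {\Tr e^{-\beta\mathcal H}}
 \le\Big(\frac{\Tr e^{-\beta\mathcal H'}}{\Tr e^{-\beta\mathcal H}}\Big)^{\tau/\beta}
 \le e^{3\beta\Gamma Lb^2},
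\]
where $\cosh2b-1\le3b^2$ was used. Sum over the $2^{L/\ell}$ sign patterns that
are constant on each interval, and apply Eq.~\eqref{eq:jensen}. For any two
times,
\[
 \overline{|u_I(\tau)-u_I(\tau')|}\le(\lambda+1/\ell)/b+3\beta\Gamma b .
\]
Finally, $T\int u_I^2d\tau-s_I^2$ is the average over $\tau,\tau'$ of
$\frac12(u_I(\tau)-u_I(\tau'))^2\le|u_I(\tau)-u_I(\tau')|$.
\end{proof}

\section{Halving the temperature}

The proof uses the duplicated variables of Ref.~\cite{Lebowitz}. A related
question about graph coverings is studied in Ref.~\cite{Watanabe}.

\begin{proof}[Proof of Lemma~\ref{lem:double}]
Let $h>0$. By continuity of $m(h)$ one may take $\Gamma>0$. The Trotter model at
$(2\beta,2N)$ is a double cover of that at $(\beta,N)$, with the same couplings
$K_e$ and the same field $k$. Let $\sigma,\sigma'$ be the spins on the two
sheets, and put $t=(\sigma+\sigma')/2$ and $q=(\sigma-\sigma')/2$. The Boltzmann
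exponent is
\[
 2\sum_{e=xy}K_e(t_xt_y+\epsilon_eq_xq_y)+2k\sum_xt_x .
\]
Here $\epsilon_e=-1$ on the temporal edges that connect the sheets, and
$\epsilon_e=1$ otherwise. Two independent copies at $(\beta,N)$ correspond to
$\epsilon\equiv1$. In both cases the magnetization is $\langle t_x\rangle$.

The set $U=\{x:t_x\ne0\}$ has weight $Z_k(U)Z^\epsilon(U^c)$. The first factor is
the Ising partition function on $U$ with couplings $2K_e$ and field $2k$. The
second is that on $U^c$ with couplings $2\epsilon_eK_e$ and no field. For
$\epsilon\equiv1$, Griffiths' inequalities make the logarithm of each factor
supermodular in $U$. The law of $U$ then satisfies the FKG inequality
\cite{FKG}.

The ratio $Z^\epsilon(U^c)/Z^1(U^c)$ is the random-cluster probability on $U^c$
that no open cycle has an odd number of edges with $\epsilon_e=-1$. This event is
decreasing and the free random-cluster measure increases with its domain, so the
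ratio increases with $U$. The conditional mean of $t_x$ given $U$ does not depend
on $\epsilon$ and also increases with $U$. By the FKG inequality,
$\langle t_x\rangle$ is at least as large on the cover.

Let $N\to\infty$ and $L\to\infty$. Then $m(h)$ does not decrease along
$T,T/2,T/4,\dots$, and it converges to its value at $T=0$. Now let
$h\downarrow0$.
\end{proof}

\section{Mean-field bound}

The derivation follows the random-current argument of Duminil-Copin and Tassion
\cite{DT}, with the dependence on each edge kept explicit.

\begin{proof}[Proof of Lemma~\ref{lem:ABF}]
Consider the finite Trotter model, with couplings $K_{xy}$ and magnetization $M$.
Represent the field $k$ by edges to a ghost vertex $\mathfrak g$. Let $U$ be the
set of vertices not connected to $\mathfrak g$ in the sum of two independent
sourceless currents, and let $\mathbf E$ be the expectation over $U$. Let
$G_U(x)$ be the zero-field correlation $\langle\sigma_0\sigma_x\rangle$ of the
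model restricted to $U$, set to zero unless $0,x\in U$. The switching lemma
\cite{Aizenman} gives
\begin{gather*}
 \mathbf E\,1_{0\in U}=1-M^2,\qquad
 \langle\sigma_0;\sigma_x\rangle=\mathbf E\,G_U(x),\\
 M\langle\sigma_0;\sigma_x\sigma_y\rangle\ge
 \mathbf E\big[G_U(x)1_{y\notin U}+G_U(y)1_{x\notin U}\big].
\end{gather*}

To see the last inequality, note that $\langle\sigma_0;\sigma_x\sigma_y\rangle$ is
the normalized weight of current pairs with sources
$\{0,\mathfrak g\}\triangle\{x,y\}$ and $\emptyset$ in which $0$ is not connected
to $\mathfrak g$. Exactly one of $x,y$, say $x$, is connected to $0$. Condition
on the cluster of $0$, and give the second current the sources
$\{y,\mathfrak g\}$. By Griffiths' inequalities this multiplies the weight by at
most $M$. Switching the sources $\{y,\mathfrak g\}$ and then conditioning on $U$
gives $\mathbf E[G_U(x)1_{y\notin U}]$.

For any $U\ni0$, the Simon-Lieb inequality \cite{Lieb,DT} states
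\[
 M\le\sum_{x\in U}G_U(x)\Big(\tanh k+M\sum_{y\notin U}\tanh K_{xy}\Big).
\]
Averaging over $U$,
\[
 M(1-M^2)\le k\,\partial_kM+M^2\sum_e\tanh K_e\;\partial M/\partial K_e .
\]
Use $\tanh K_e\le K_e$ on spatial edges and $\tanh K_e\le1$ on temporal edges. As
$N\to\infty$, the sum of the temporal derivatives tends to
$-2\Gamma\partial_\Gamma M$.

Now let $M(t,h)$ be the magnetization of the quantum ring with couplings $e^tJ$
and transverse field $e^{-2t}\Gamma$. It increases in $t$ and $h$, and the last
inequality becomes
\[
 1-h\,\partial_h\ln M\le M^2+\tfrac12\partial_tM^2 .
\]
Integrate with $dt\,dh/h$ over $[t_1,t_2]\times[\epsilon,1]$. By monotonicity and
$M\le1$,
\begin{equation}
 (t_2-t_1)\ln\frac{M(t_1,\epsilon)}\epsilon
 \le\Big(t_2-t_1+\frac12\Big)\int_\epsilon^1M(t_2,h)^2\,\frac{dh}h .
 \label{eq:int}
\end{equation}
This inequality survives the limits $L\to\infty$ and $T\to0$.

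By hypothesis, the left side diverges for $t_1=0$ as $\epsilon\downarrow0$. Hence
$\int_0^1M(t,h)^2\,dh/h=\infty$ for every $t>0$. It follows that, for each
$t_1>0$, $\ln M(t_1,\epsilon)/\ln\epsilon\to0$ along some sequence
$\epsilon\downarrow0$. Divide Eq.~\eqref{eq:int} by $\ln(1/\epsilon)$ and follow
this sequence, to obtain $t_2-t_1\le(t_2-t_1+\frac12)M(t_2,0+)^2$. Let
$t_1\downarrow0$ and rescale all energies by $e^{-t_2}$.
\end{proof}

\end{document}
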